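\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\pf}{\noindent{\it Proof.} }

\begin{document}

\begin{center}
{\Large\bf STATIONARY POINTS OF A COUPLED RICCI FLOW\\[3pt] AND THE THURSTON NORM}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
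\end{center}

\begin{abstract}
We classify the solutions of Einstein's equation with a free scalar field $\phi$ on closed three-manifolds. They are the stationary points of the normalized Ricci flow coupled with the heat equation. On a hyperbolic manifold $M$ there is exactly one solution for each class $[d\phi]\in H^1(M,\R)$. It has negative curvature and is an attractor of the flow. Its volume is a strictly convex function of the class, which grows like the Thurston norm and, on fibered classes, determines the Weil--Petersson translation length of the monodromy.
\end{abstract}

\section{Introduction}

In dimension three, Einstein's equation in the vacuum is completely understood. Perelman \cite{P} determined by the Ricci flow which closed manifolds carry a solution, and for negative Einstein constant the solution is unique by Mostow rigidity. One would like to have both statements when the equation has a matter source. The simplest source is a free scalar field $\phi$.

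Let $M$ be a closed, connected, oriented three-manifold. The field enters only through $\theta=d\phi$. We allow $\theta$ to be any closed one-form, so that $\phi$ may be multivalued, for instance circle-valued. The coupled Ricci flow is
\begin{equation}\label{flow}
\partial_t g=-2Ric+2\,\theta\otimes\theta,\qquad \partial_t\theta=d\dv\theta ,
\end{equation}
and it preserves the class $[\theta]\in H^1(M,\R)$. Its basic theory is due to List \cite{L} and M\"uller \cite{M}. Guo, Huang and Phong \cite{GHP} proved a pseudo-locality theorem for it, and showed that its Type I singularities are modeled on Ricci solitons with constant scalar field. The matter field is thus invisible at such a singularity, and its effect has to be sought as $t\to\infty$.

The solutions of (\ref{flow}) which change only by scaling satisfy $Ric-\theta\otimes\theta=\lambda g$ and $\dv\theta=0$. By the Bochner formula $\theta=0$ when $\lambda\ge0$. We therefore normalize $\lambda=-2$, and call $(g,\theta)$ a {\it stationary point} if
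\begin{equation}\label{E}
Ric=-2g+\theta\otimes\theta,\qquad d\theta=0,\qquad \dv\theta=0 .
\end{equation}
Equations of this kind describe collapsed limits of the Ricci flow, as shown by Lott \cite{Lo}. Their analogues over surfaces, with more general targets, were solved by Lafuente and Thompson \cite{LT}. On a hyperbolic three-manifold, infinitesimal rigidity \cite{Ko} gives a solution when $[\theta]$ is small. We know of no earlier existence result for large classes, nor of any global uniqueness result. Our first theorem settles both questions.

\begin{theorem}\label{T1}
{\rm [Existence and uniqueness]}

{\rm (a)} Let $(g,\theta)$ be a stationary point on $M$. Either its sectional curvatures lie in $[-2,0)$ and $M$ is hyperbolic, or $\theta$ is parallel and $g$ is locally the product of a line and a surface of curvature $-2$.

{\rm (b)} If $M$ is hyperbolic, then for each $a\in H^1(M,\R)$ there is a stationary point $(g_a,\theta_a)$ with $[\theta_a]=a$. It is unique up to diffeomorphisms homotopic to the identity.
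\end{theorem}

These metrics play for (\ref{flow}) the role which the hyperbolic metric plays for the Ricci flow.

\begin{theorem}\label{T2}
Let $M$ be hyperbolic, and let $(g(t),\theta(t))$ be a maximal solution of {\rm(\ref{flow})} in the class $a$. Assume either that

{\rm (a)} the initial data are sufficiently $C^\infty$-close to $(g_a,\theta_a)$, or that

{\rm (b)} the solution exists for all time, with $|Rm|=O(t^{-1})$ and ${\rm diam}=O(t^{1/2})$.

\noindent Then the solution exists for all time, and $(g(t)/4t,\theta(t))$ converges smoothly to a pull-back of $(g_a,\theta_a)$.
\end{theorem}

We do not treat flows which become singular, nor immortal flows without the bounds in (b).

Theorem \ref{T1} attaches to a hyperbolic manifold a function
$$V(a)=\Vol(M,g_a)$$
on $H^1(M,\R)$, with $V(0)$ the hyperbolic volume. Let $\|a\|$ be the Thurston norm \cite{T2}. Kronheimer and Mrowka \cite{KM} characterized this norm as an extremum, over all metrics, of an expression involving the scalar curvature; see also Stern \cite{S}. It turns out to be encoded in the single canonical family $g_a$.

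\begin{theorem}\label{T3}
Let $M$ be hyperbolic. Then $V$ is real analytic with positive definite Hessian, and
\begin{equation}\label{TN}
\Big(V(0)^2+\frac{\pi^2}{2}\|a\|^2\Big)^{1/2}\ \le\ V(a)\ \le\ V(0)+\frac{\pi}{\sqrt2}\|a\| .
\end{equation}
The map $a\mapsto (\sqrt2\,\pi)^{-1}[\star\theta_a]$ is a diffeomorphism from $H^1(M,\R)$ onto the interior of the unit ball of the dual Thurston norm in $H^2(M,\R)$.
\end{theorem}

A main step is to describe $g_{sa}$ for $s\to\infty$ when $a$ is fibered. We normalize the Weil--Petersson metric by $\|\mu\|^2=\int|\mu|^2dA$, where $\mu$ is a harmonic Beltrami differential and $dA$ is the area form of curvature $-1$.

\begin{theorem}\label{T4}
Let $M$ be hyperbolic and let $a$ be a primitive integral fibered class, with fiber $F$ and monodromy $\psi$. Let $\ell(\psi)$ be the Weil--Petersson translation length of $\psi$. Then $\theta_{sa}$ has no zeros for large $s$, and
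$$V(sa)=\frac{\pi|\chi(F)|}{\sqrt2}\,s+\frac{\ell(\psi)^2}{2\sqrt2}\,s^{-1}+O(s^{-3}).$$
\end{theorem}

This has consequences whose statements do not involve (\ref{E}). Let $\lambda(\psi)$ be the dilatation of $\psi$.

\begin{corollary}\label{C1}
In the notation of Theorem \ref{T4}:

{\rm (a)} the function $a/\|a\|\mapsto|\chi(F)|\,\ell(\psi)^2$ extends to a continuous convex function on each open fibered face of the Thurston norm ball;

{\rm (b)} $V(0)\le\sqrt{\pi|\chi(F)|/2}\;\ell(\psi)\le\pi|\chi(F)|\log\lambda(\psi)$.
\end{corollary}

Part (a) is a Weil--Petersson counterpart of Fried's theorem on the dilatation \cite{Fr}. For closed manifolds, part (b) improves by a factor of three the inequalities of Brock--Bromberg \cite{BB} and Kojima--McShane \cite{KMc}.

Everything rests on Lemma \ref{squares}, which writes the second variation of the action as a sum of squares. For $\theta=0$ it is the classical Bochner argument for rigidity \cite{Ko}. For $\theta\neq0$ the weight $2-|\theta|^2$ plays the part of the resolvent term in the proof that the Weil--Petersson curvature is negative \cite{Tr,W}. The scheme of combining such a formula with a control of degenerations is that of Hodgson and Kerckhoff \cite{HK}. The proof of Theorem \ref{T4} uses Moncrief's reduction of $2+1$ gravity to Teichm\"uller space \cite{Mo} and the adiabatic method of Fine \cite{Fi}. The passage from fibered to general classes by virtual fibering is borrowed from work of Liu \cite{Liu} and Friedl--L\"uck \cite{FL} on $L^2$-torsion.

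\section{The curvature of a stationary point}

We identify vectors and one-forms by the metric, and write $\Delta=-\nabla^*\nabla$. For a metric $g$ and a closed one-form $\theta$, set
$$p=|\theta|^2,\qquad w=2-p,\qquad B=\nabla\theta,\qquad S=R-p,\qquad P=Ric+2g-\theta\otimes\theta,$$
$$G=Ric-\tfrac12Rg,\qquad T=\tfrac12wg+\theta\otimes\theta .$$
The tensor $B$ is symmetric, and $G-T=P-\frac12(\tr P)g$. Let $b(k)=\dv k-\frac12d\tr k$ be the Bianchi operator. For a vector field $X$ and a closed one-form $\eta$ we have
\begin{equation}\label{bianchi}
b(P)=-(\dv\theta)\theta,\qquad b(\cL_Xg)=\Delta X+Ric(X),\qquad \Delta\eta=d\dv\eta+Ric(\eta).
\end{equation}

\begin{lemma}\label{curv}
At a stationary point, either $w>0$ everywhere, or $w\equiv0$ and $B\equiv0$. The plane with unit normal $\nu$ has sectional curvature $-\frac12w-\theta(\nu)^2\ge-2$, and $Ric\le-wg$. Each covariant derivative of $Rm$ and of $\theta$ is bounded by a universal constant.
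\end{lemma}

\pf The Bochner formula gives
\begin{equation}\label{boch}
\Delta w=2pw-2|B|^2 .
\end{equation}
At a maximum of $p$ this forces $pw\ge0$, so $p\le2$. Then $\Delta w\le4w$, and the strong maximum principle gives the alternative. In dimension three the plane normal to $\nu$ has curvature $-G(\nu,\nu)$, and here $G=T$. The universal cover therefore has bounded curvature and infinite injectivity radius. In harmonic coordinates on it, (\ref{E}) is an elliptic system, and the derivative bounds follow. Q.E.D.

\medskip
If $w\equiv0$, the metric splits locally by de Rham's theorem. If $w>0$, then $M$ is negatively curved, hence hyperbolic by geometrization \cite{P}. This proves Theorem \ref{T1}(a). Since a closed manifold cannot carry both a hyperbolic and an $\mathbb H^2\times\R$ structure, every stationary point on a hyperbolic manifold has $w>0$.

\section{The second variation of the action}

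\subsection{The action and its Hessian}

Consider the action $\cE(g,\theta)=\int_M(R+2-p)\,dV$. A {\it variation} is a pair $\Psi=(k,\eta)=(\dot g,\dot\theta)$ with $\eta$ closed, but not necessarily exact. We have
\begin{equation}\label{first}
\dot\cE=-\int\ip{G-T,k}-2\int\ip{\theta,\eta},\qquad (\star\theta)^{\displaystyle\cdot}=\star\xi,\qquad \xi:=\eta-k\theta+\tfrac12(\tr k)\theta .
\end{equation}

In the rest of this section $(g,\theta)$ is a stationary point with $w>0$. The linearization of (\ref{E}) is $\dot P=0$, $\dv\xi=0$, and we have $\dot S=\tr\dot P$. For a second variation $\tilde\Psi=(\tilde k,\tilde\eta)$, set
\begin{equation}\label{Q}
Q(\Psi,\tilde\Psi)=\frac12\int\big\langle\dot P-\tfrac12\dot Sg,\tilde k\big\rangle+\int\ip{\xi,\tilde\eta}.
\end{equation}
By (\ref{first}) this is $-\frac12$ times the Hessian of $\cE$, so it is symmetric. The variations $\Psi_X=(\cL_Xg,\,d(\theta(X)))$ will be called {\it trivial}. For them $\dot P=0$ and $\star\xi$ is exact, so $Q(\Psi_X,\cdot)=0$.

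\subsection{A gauge-fixing lemma}

It is better to use the variation of $g-\frac12\theta\otimes\theta$ than that of $g$. Define $h$, $\Gamma$ and $\cA$ by
$$k=2h+\tfrac12(\theta\otimes\eta+\eta\otimes\theta),\qquad \Gamma(\Psi)=b(h)-\tfrac12B\eta,\qquad \cA X=\Delta X-2X-\theta(X)\theta .$$
The operator $\cA$ is self-adjoint and $\le-2$, hence invertible.

\begin{lemma}\label{gauge}
{\rm (a)} $2\Gamma(\Psi_X)=\cA X'$, where $X'=X-\frac12\theta(X)\theta$. For every $\Psi$ there is a unique $X$ with $\Gamma(\Psi+\Psi_X)=0$.

{\rm (b)} $\dot S=2\dv\Gamma(\Psi)+(4-\Delta)\tr h$.
\end{lemma}

\pf Since $\theta$ and $\eta$ are closed and $\dv\theta=0$, we have $b(\theta\otimes\eta+\eta\otimes\theta)=(\dv\eta)\theta$. Thus
\begin{equation}\label{Gam}
2\Gamma(\Psi)=b(k)-\tfrac12(\dv\eta)\theta-B\eta .
\end{equation}
Take $\Psi=\Psi_X$ and put $u=\theta(X)$. By (\ref{bianchi}), $\Delta(u\theta)=(\Delta u)\theta+2B\,du+uRic(\theta)$, so
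$$2\Gamma(\Psi_X)=\Delta X'+Ric(X')+uRic(\theta).$$
Now $Ric(\theta)=-w\theta$ and $uw=2\theta(X')$, which gives the formula in (a). The map $X\mapsto X'$ has the inverse $X=X'+w^{-1}\theta(X')\theta$, and (a) follows.

The usual variation formula for the scalar curvature and (\ref{E}) give
$$\dot S=\dv b(k)-\tfrac12\Delta\tr k+2\tr k-2\ip{\theta,\eta}.$$
We insert (\ref{Gam}) and $\tr k=2\tr h+\ip{\theta,\eta}$. The terms in $\eta$ cancel, because by (\ref{bianchi})
$$\tfrac12\Delta\ip{\theta,\eta}=Ric(\theta,\eta)+\ip{B,\nabla\eta}+\tfrac12\ip{\theta,d\dv\eta}=\dv\big(B\eta+\tfrac12(\dv\eta)\theta\big).$$
This proves (b). Q.E.D.

\subsection{A positivity lemma}

For a field of endomorphisms $A$, define $\curl A$ by
$$(\curl A)(X\times Y)=(\nabla_XA)Y-(\nabla_YA)X .$$
By Stokes' theorem $\curl$ is formally self-adjoint. Given a variation, set
$$mX=hX+\tfrac12\eta(X)\theta,\qquad \sigma=(\curl m)^\top .$$

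\begin{lemma}\label{squares}
If $\tr h=0$, then
\begin{equation}\label{sos}
Q(\Psi,\Psi)=\int\Big(\tr(\sigma^2)+\frac w2|h|^2+\frac34|\xi|^2+\frac{w^2}{16}|\eta|^2\Big).
\end{equation}
If moreover $\Gamma(\Psi)=0$, then $\sigma$ is symmetric, so that $\tr(\sigma^2)=|\sigma|^2$.
\end{lemma}

\pf Since $\eta$ is closed,
\begin{equation}\label{curlm}
(\curl m)(X\times Y)=(\nabla_Xh)Y-(\nabla_Yh)X+\tfrac12\big(\eta(Y)BX-\eta(X)BY\big).
\end{equation}
Pair the right side with a third vector $Z$. The cyclic sum vanishes because $h$ and $B$ are symmetric, so $\tr\sigma=0$. The skew part of $\sigma$ is determined by the contraction in $X$ and $Z$, which equals
\begin{equation}\label{skew}
\dv h-d\tr h-\tfrac12B\eta=\Gamma(\Psi)-\tfrac12d\tr h .
\end{equation}
This proves the last assertion.

Since $m+m^\top=k$, the variation is tangent to the metrics $g_\tau(X,X)=|e_\tau X|^2$, where $e_\tau=I+\tau m$. We use $e_\tau$ to carry the Levi-Civita connection of $g_\tau$, the tensors $G$ and $T$, and the vector dual to $\theta+\tau\eta$ to the fixed Euclidean bundle $(TM,g)$. A prime denotes their derivatives at $\tau=0$. Write $\nabla'_X=(\sigma_1X)\times\cdot\,$, and recall the identity
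$$AX\times Y+X\times AY=(\tr A-A^\top)(X\times Y).$$
Differentiating the condition of zero torsion gives $\curl m=\sigma_1^\top-\tr\sigma_1$, so $\sigma_1=\sigma$. The curvature is $R(X,Y)=G(e_\tau X\times e_\tau Y)\times\cdot\,$. Differentiating it gives, with $\kappa=\tr m$,
$$\curl\sigma=G'+G(\kappa-m^\top).$$
At $\tau=0$ we have $G=T$, and $G'-T'=\dot P-\frac12\dot Sg$ is symmetric. Hence
\begin{equation}\label{Q2}
Q(\Psi,\Psi)=\int\Big(\tr(\sigma^2)-\ip{T',m}-\ip{T(\kappa-m^\top),m}+\ip{\xi,\eta}\Big).
\end{equation}

Now let $\tr h=0$ and put $y=h\theta$. Then $\kappa=\frac12\ip{\theta,\eta}$, and
$$m\theta=y+\kappa\theta,\qquad m^\top\theta=y+\tfrac p2\eta,\qquad \theta'=\eta-m^\top\theta=\tfrac w2\eta-y,\qquad \xi=\tfrac w2\eta-2y .$$
From $T'=-\ip{\theta,\theta'}I+\theta'\otimes\theta+\theta\otimes\theta'$ we obtain
$$\ip{T',m}=\big\langle\tfrac w2\eta-y,\ 2y+\tfrac p2\eta\big\rangle .$$
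Next, $\tr(m^2)=|h|^2+\ip{y,\eta}+\kappa^2$ and $\frac w2+\frac p2=1$, so
\begin{align*}
\ip{T(\kappa-m^\top),m}&=\kappa\big(\tfrac w2\kappa+\ip{\theta,m\theta}\big)-\tfrac w2\tr(m^2)-\ip{m^\top\theta,m\theta}\\
&=-\tfrac w2|h|^2-|y|^2-\ip{y,\eta}.
\end{align*}
The last three terms in (\ref{Q2}) therefore add up to
$$\frac w2|h|^2+3|y|^2-\frac{3w}2\ip{y,\eta}+\frac{w^2}4|\eta|^2=\frac w2|h|^2+\frac34|\xi|^2+\frac{w^2}{16}|\eta|^2 .$$
Q.E.D.

\begin{proposition}\label{pos}
If $\dot S=0$, then $Q(\Psi,\Psi)\ge0$, with equality only when $\Psi$ is trivial.
\end{proposition}

\pf Adding a trivial variation changes neither $\dot S$ nor $Q$, so we may assume $\Gamma(\Psi)=0$. Then $\tr h=0$ by Lemma \ref{gauge}(b). By Lemma \ref{squares}, $Q(\Psi,\Psi)>0$ unless $h=0$ and $\eta=0$. Q.E.D.

\section{Proof of the existence and uniqueness theorem}

From now on $M$ is hyperbolic. Let $\cM$ be the set of stationary points modulo diffeomorphisms homotopic to the identity, with the quotient of the $C^\infty$ topology. It is Hausdorff, because diffeomorphisms act properly on metrics. We must show that the period map $\cM\to H^1(M,\R)$ is bijective.

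\subsection{Local deformations}

Fix a background metric $g$. For a metric $\tilde g$ and a class $\tilde a$, let $\tilde\theta$ be the $\tilde g$-harmonic form in $\tilde a$. Following DeTurck, set
\begin{equation}\label{cP}
\cP(\tilde g,\tilde a)=P(\tilde g,\tilde\theta)-\tfrac12\cL_W\tilde g,\qquad W=b_g(\tilde g).
\end{equation}
If $\cP=0$, then (\ref{bianchi}) gives $\Delta W+Ric(W)=0$ for the metric $\tilde g$. When $Ric(\tilde g)<0$ it follows that $W=0$, so $(\tilde g,\tilde\theta)$ is a stationary point. The derivative of $\cP$ in $\tilde g$ at $\tilde g=g$ is
\begin{equation}\label{Lk}
Lk=\dot P-\tfrac12\cL_{b(k)}g=-\tfrac12\Delta_Lk+2k-\theta\otimes\eta-\eta\otimes\theta .
\end{equation}
Here $\Delta_L$ is the Lichnerowicz Laplacian, and $\eta$ is the exact form determined by $\dv\xi=0$. The map $k\mapsto\eta$ has order zero, so $L$ is Fredholm of index zero.

\begin{lemma}\label{open}
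The period map is a local homeomorphism. Its local inverses are represented by real analytic families in $C^{2,\alpha}$.
\end{lemma}

\pf Let $(g,\theta)$ be a stationary point, so that $Ric<0$, and let $Lk=0$. By (\ref{bianchi}) we have $b(\dot P)=0$, hence $(\Delta+Ric)b(k)=0$. Thus $b(k)=0$ and $\dot P=0$. Since $\eta$ is exact and $\dv\xi=0$, we get $Q(\Psi,\Psi)=0$. By Proposition \ref{pos}, $k=\cL_Xg$. Then $(\Delta+Ric)X=b(k)=0$, and $k=0$.

So $L:C^{2,\alpha}\to C^\alpha$ is invertible. The map $\cP$ is real analytic, and the implicit function theorem gives one zero near $g$ for each nearby class. These zeros are smooth stationary points. Conversely, since $\Delta+Ric$ is invertible, any stationary point near $(g,\theta)$ can be moved by a diffeomorphism near the identity so that $b_g(\tilde g)=0$. It is then one of these zeros. Q.E.D.

\subsection{A compactness lemma}

\begin{lemma}\label{compact}
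A sequence of stationary points $(g_i,\theta_i)$ on $M$ with bounded volume has a subsequence which converges in $\cM$.
\end{lemma}

\pf It suffices to bound the injectivity radii from below. The diameters are then bounded, and Lemma \ref{curv} gives a subsequence which converges smoothly after pull-back by diffeomorphisms. Since ${\rm Out}(\pi_1M)$ is finite, we can arrange that these are homotopic to the identity.

Let $\sys_i$ be twice the injectivity radius function of $g_i$, and suppose that $\min\sys_i\to0$. We recall the thick-thin decomposition for curvature in $[-2,0)$ \cite{BGS}. There is a universal $\delta_0$ such that, for $\delta\le\delta_0$, the set $\{\sys_i<\delta\}$ is a disjoint union of open solid tori. Their cores are the primitive closed geodesics of length less than $\delta$, which are simple. Within a tube, $\sys_i$ increases strictly along the rays normal to the core, so the tubes for different $\delta$ are concentric.

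Each $\delta_0$-tube with core shorter than $\delta_0/2$ contains an embedded ball of radius $\delta_0/4$, so the number of these tubes is bounded. After passing to a subsequence we can therefore fix $\delta<\delta_0$ with the following property. The primitive geodesics of $g_i$ of length at most $\delta$ form a link $\Lambda_i$ with a fixed number $n\ge1$ of components, and all their lengths tend to $0$.

The sets $\{\sys_i\ge\delta/4\}$ are connected, so the volume bound gives a bound for their diameters. Choose base points with $\sys_i\ge\delta$, and pass to a smooth pointed limit, under which $\sys_i$ converges locally uniformly. Fix a large $j$ and let $M'=\{\sys_j\ge\delta/2\}$. This is the exterior of $\Lambda_j$. For $i\ge j$ we obtain almost isometric embeddings $\Phi_i$ of a neighborhood of $M'$ into $(M,g_i)$, with
$$\{\sys_i\ge\delta\}\subset\Phi_i(M')\subset\{\sys_i>\delta/4\}.$$
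The set $\{\delta/4<\sys_i<\delta\}$ consists of $n$ shells homeomorphic to $T^2\times\R$. Each must contain exactly one of the $n$ tori of $\Phi_i(\partial M')$, and that torus separates its two ends. Such a torus projects onto $T^2$ with degree one, so it is incompressible and isotopic to a level torus \cite{Wa}. Thus $\Phi_i(M')$ is the exterior of $\Lambda_i$, and $M$ is obtained from $M'$ by Dehn filling along slopes $\mu_i^1,\dots,\mu_i^n$.

The distance $R_i$ from $\Lambda_i$ to $\{\sys_i\ge\delta/4\}$ tends to infinity, because under a curvature bound the injectivity radius can decay only at a controlled rate. A loop in a shell representing $\mu_i^l$ lifts to a loop in the universal cover which winds once around a geodesic, at distance at least $R_i$. By the Rauch comparison theorem its length is at least $2\pi R_i$. Hence on each boundary torus of $M'$, any given slope occurs for only finitely many $i$.

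By Lemma \ref{drill} in the Appendix, the interior of $M'$ is hyperbolic. By Thurston's Dehn surgery theorem \cite{T1}, the fillings are hyperbolic for large $i$, with closed geodesics whose lengths tend to zero. All of them are homeomorphic to $M$, and this contradicts Mostow rigidity. Q.E.D.

\subsection{Completion of the proof of Theorem \ref{T1}}

At a stationary point $S=-6$, so $\cE=-4\Vol$. By (\ref{first}), along any family of stationary points,
\begin{equation}\label{dV}
(\Vol)^{\displaystyle\cdot}=\frac12\int\eta\wedge\star\theta .
\end{equation}
Consider a lift to $\cM$ of an interval of the ray $s\mapsto sa$, $s\ge0$, and let $f(s)$ be its volume. Then (\ref{dV}) and $0\le p\le2$ give
\begin{equation}\label{fprime}
0\le sf'(s)=\frac12\int p\le f(s).
\end{equation}
So $f$ is nondecreasing and $f/s$ is nonincreasing. In particular $f$ is bounded on bounded intervals. By Lemma \ref{compact} the lift has an accumulation point at each finite end of its interval, and by Lemma \ref{open} it extends across that end. Thus every point of $\cM$ over the ray lies on a lift of the whole ray.

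Over $s=0$ we have $\theta=0$ and $g$ is hyperbolic, so this fiber is a single point by Mostow rigidity. Lifts through a given point are unique. Hence the fiber over $a$ is also a single point. Q.E.D.

\section{Convergence of the flow}

We now prove Theorem \ref{T2}. Write $(g,\theta)=(g_a,\theta_a)$.

\medskip
(a) Divide the evolving metric by $1+4t$, and use the time $\tau=\frac14\log(1+4t)$. Write the resulting pair as $(\tilde g,\tilde\theta)$, with $\tilde\theta=\theta+dv$, and modify the flow by the diffeomorphisms generated by $W=b_g(\tilde g)-2v\theta$. We obtain the system
$$\partial_\tau\tilde g=-2P(\tilde g,\tilde\theta)+\cL_W\tilde g,\qquad \partial_\tau v=\dv\tilde\theta+\tilde\theta(W),$$
which is strictly parabolic near the equilibrium $(g,0)$. With $\eta=dv$ and $W=b(k)-2v\theta$, its linearization there is
\begin{align}
(k,v)&\mapsto(-2\dot P,\ \dv\xi)+(\cL_Wg,\ \theta(W))\label{lin1}\\
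&\ =\big(\Delta_Lk-4k-4vB,\ \ \Delta v-2pv-\ip{k,B}\big).\label{lin2}
\end{align}
This operator is self-adjoint for the norm $\int(|k|^2+4v^2)$.

Let $(k,v)$ be an eigenvector with eigenvalue $\lambda\ge0$. By (\ref{bianchi}), $b(\dot P)=-(\dv\xi)\theta$. So the map $(k,v)\mapsto b(k)-2v\theta$ annihilates the first term of (\ref{lin1}), and we get $\lambda W=\cA W$. Hence $W=0$. The trace of (\ref{lin2}) gives $\lambda\tr k=(\Delta-4)\tr k$, so $\tr k=0$. Thus $\dot P=-\frac\lambda2k$ is trace-free and $\dv\xi=\lambda v$. By Proposition \ref{pos},
$$0\le Q(\Psi,\Psi)=-\frac\lambda4\int(|k|^2+4v^2).$$
So $\lambda=0$ and $(k,v)=(\cL_Xg,\theta(X)+c)$ for a constant $c$. The condition $W=0$ reads $\cA X=2c\,\theta$. The kernel is therefore one-dimensional, and the rest of the spectrum is negative.

The kernel is tangent to a curve of equilibria. Indeed, we can add a small constant to $v$, and then restore $W=0$ by a diffeomorphism, since $\cA$ is invertible. The generalized principle of linearized stability \cite[Theorem 2.1]{PSZ} states that in this situation all nearby solutions exist for all time and converge exponentially to a point of the curve. The convergence is smooth by parabolic regularity. Then $W$ decays exponentially, so the diffeomorphisms converge as well. This proves (a).

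\medskip
(b) We follow Hamilton's argument for the Ricci flow \cite{H}. Along (\ref{flow}) we have \cite{L}
\begin{equation}\label{evol}
\partial_tp\le\Delta p-2p^2,\qquad \partial_tS=\Delta S+2|Ric-\theta\otimes\theta|^2+2(\dv\theta)^2 .
\end{equation}
Hence $p\le1/(2t)$ and $S\ge-3/(2t)$, and $t^{-3/2}\Vol(g(t))$ is nonincreasing. Its limit is positive, because $M$ has positive simplicial volume and $|Rm|=O(t^{-1})$ \cite{Gr}.

With the diameter bound and the derivative estimates of \cite{L}, it follows that some sequence of blow-downs converges smoothly to a flow on $M$. As in Lemma \ref{compact}, we may take its class to be $a$. On the limit $t^{-3/2}\Vol$ is constant, so $S\equiv-3/(2t)$. Then (\ref{evol}) forces $Ric-\theta\otimes\theta=-g/(2t)$ and $\dv\theta=0$. By Theorem \ref{T1}, the limit at $t=1/4$ is $(g_a,\theta_a)$ up to a diffeomorphism. So part (a) applies at some large time. Q.E.D.

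\section{Fibered classes and Weil--Petersson geodesics}

In this section we prove Theorem \ref{T4}. By uniqueness, it is enough to construct one stationary point in the class $sa$ and to compute its volume. Put $\e=\sqrt2/s$. A quantity is {\it negligible} if it is $O(\e^j)$ for every $j$.

\subsection{Formal solutions}

Write $M$ as the quotient of $F\times\R$ by $(y,z)\mapsto(\psi y,z+1)$. All objects on $F\times\R$ will be equivariant under this map. Take $\theta=s\,dz$ and
$$g=\e^{-2}N^2dz^2+\gamma_{ij}(dy^i+Y^idz)(dy^j+Y^jdz).$$
Let $K$ be the curvature of $\gamma$, and let $D=\partial_z\gamma-\cL_Y\gamma$. The fibers have second fundamental form $\e D/2N$. The Gauss equation gives $-\e\,\cE=U+\e^2J$, where
$$U=\int_0^1\!\!\int_F\Big(\frac2N-2N(K+1)\Big)dA\,dz,\qquad J=\int_0^1\!\!\int_F\frac{|D|^2-(\tr D)^2}{4N}\,dA\,dz .$$

We use three facts about the Teichm\"uller space $\mathcal T$ of $F$.
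\begin{itemize}
\item The metrics of curvature $-2$ form a bundle over $\mathcal T$ with contractible fiber \cite{EE}. So there is a smooth $\psi$-equivariant section $x\mapsto\gamma_x$.
\item Along a path $x(z)$ we have $\partial_z\gamma_x=q+\cL_{Y_x}\gamma_x$, with $q$ trace-free and divergence-free \cite{Tr}. In our normalization $\frac14\int_F|q|^2dA=\|x'\|^2_{WP}$.
\item The pseudo-Anosov map $\psi$ has an axis: a Weil--Petersson geodesic $x_0(z)$ of speed $\ell(\psi)$ with $x_0(z+1)=\psi x_0(z)$ \cite{DW}. Since the curvature is negative \cite{Tr,W}, the only equivariant Jacobi fields along $x_0$ are the multiples of $x_0'$.
\end{itemize}

\begin{lemma}\label{formal}
For small $\e$ there are metrics $g_\e$ with uniformly bounded geometry and volume $O(\e^{-1})$, and $g_\e$-harmonic forms $\theta_\e\in sa$, such that $P$ and its derivatives are negligible, $c\e^2\le w\le C\e^2$ with $c>0$, and
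$$-\e\,\cE(g_\e,\theta_\e)=4\pi|\chi(F)|+\e^2\ell(\psi)^2+O(\e^4).$$
\end{lemma}

\pf We set $\gamma=e^{2u}\gamma_{x(z)}$ and $Y=Y_x-Z$, and regard $U+\e^2J$ as a functional of $(u,N,Z,x)$. It is invariant under translation in $z$. With $\Delta$ and $dA_x$ now taken with respect to $\gamma_x$,
$$U=\int_0^1\!\!\int_F\big(2N(\Delta u+2)-2Ne^{2u}+2e^{2u}N^{-1}\big)dA_x\,dz .$$
For every path $x$, the point $(u,N)=(0,1)$ is critical for $U$, with value $4\pi|\chi(F)|$. The Hessian there is
\begin{equ}{}\end{equ}
\begin{equation}\label{HU}
(\dot u,\dot N)\mapsto\big(2(\Delta-4)\dot N,\ \ 2(\Delta-4)\dot u+4\dot N\big),
\end{equation}
which is invertible on smooth functions. At $(u,N)=(0,1)$ we have $D=q+\cL_Z\gamma_x$, and an integration by parts using $K=-2$ gives
\begin{equation}\label{J0}
J=\int_0^1\|x'\|^2_{WP}\,dz+\frac12\int_0^1\!\!\int_F\big(|dZ|^2+4|Z|^2\big)dA_x\,dz .
\end{equation}
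The operator $d^*d+4$ on one-forms is invertible on $C^\infty(F)$, by the Hodge decomposition.

Put $(u,N)=(0,1)+\e^2\zeta$ and divide the Euler--Lagrange equations by $\e^2$. They remain smooth in $\e^2$. At $\e=0$, the equations for $Z$ and $x$ are those of (\ref{J0}), and are solved by $Z=0$, $x=x_0$. The remaining equations then determine $\zeta$ through (\ref{HU}). The linearization at this solution is triangular. Up to constants, its diagonal blocks are (\ref{HU}), $d^*d+4$, and the Jacobi operator along $x_0$.

We can now solve for $(\zeta,Z,x)$ as formal power series in $\e^2$. If the equations hold below the order $\e^{2j}$, they can be solved at that order up to an error $c_jx_0'$ in the equation for $x$. By translation invariance, the Euler--Lagrange expression is orthogonal to the $z$-derivative of the unknowns. At order $\e^{2j}$ this says that $c_j\ell(\psi)^2=0$, so there is no error.

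The resulting series is critical for all variations of $N$ and $Y$. By invariance under fiber-preserving diffeomorphisms, it is then critical for the variations $\dot\gamma=\cL_X\gamma$ with $X$ tangent to the fibers. These variations, together with those of $u$ and $x$, span all variations of $\gamma$. By (\ref{first}), $P$ vanishes as a formal series.

Borel's lemma gives metrics $g_\e$ with this Taylor series. They have uniformly bounded geometry, as one sees in the coordinate $z/\e$, and $P$ is negligible with all its derivatives. So is $\dv\theta$, by (\ref{bianchi}). The first eigenvalue of $g_\e$ is at least $c\e^2$, so the harmonic representative $\theta_\e$ differs from $s\,dz$ by a negligible amount. The value of $\cE$ follows from (\ref{J0}).

Finally, write $N=1+\e^2N_1+O(\e^4)$. The equation for $u$ at leading order is $(4-\Delta)N_1=\frac14|q|^2$. Since $q$ does not vanish identically on any fiber, $N_1>0$. Thus $w=4\e^2N_1+O(\e^4)$ has the stated size. Q.E.D.

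\subsection{Completion of the proof of Theorem \ref{T4}}

Let $\|\cdot\|_j$ be the $H^j$ norm of $g_\e$. We write $A\lesssim A'$ if $A\le\e^{-C}A'$ for small $\e$, with a fixed $C$. Let $\cP$ and $L$ be defined by (\ref{cP}) and (\ref{Lk}), with background $g_\e$ and class $sa$.

\begin{lemma}\label{inverse}
We have $\|k\|_6\lesssim\|Lk\|_4$.
\end{lemma}

\pf We make the proof of Lemma \ref{open} quantitative. Define $Q$ by (\ref{Q}). The identities of Section 3, and the identity $b(\dot P)=0$, were derived from $P=0$ and $\dv\theta=0$. For $(g_\e,\theta_\e)$ they hold up to terms containing a factor $P$ or $\nabla P$, whose coefficients are negligible. We also have $Ric\le-c\e^2g_\e$. Hence the operators $(\Delta+Ric)^{-1}$, $\cA^{-1}$, $(4-\Delta)^{-1}$, multiplication by $w^{-1}$, and $k\mapsto\eta$ all have norm $\lesssim1$ between the natural Sobolev spaces.

Normalize $\|k\|_6=1$. Let $\rho$ be the sum of $\|Lk\|_4$ and a negligible quantity which bounds these error terms. We may assume $\rho\le1$. Applying $b$ to (\ref{Lk}) and inverting $\Delta+Ric$ gives
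$$\|b(k)\|_5+\|\dot P\|_4\lesssim\rho .$$
Choose $X$ as in Lemma \ref{gauge}(a), let $\Psi^*=\Psi+\Psi_X$, and mark the quantities attached to $\Psi^*$ by a star. Then $\|\Psi^*\|_2\lesssim1$ and $\|\Gamma(\Psi^*)\|_1+\|\dot P^*\|_0\lesssim\rho$. Lemma \ref{gauge}(b) gives $\|\tr h^*\|_1\lesssim\rho$. Since $\eta^*$ is exact and $\dv\xi^*=0$, we have $|Q(\Psi^*,\Psi^*)|\lesssim\rho$.

Formula (\ref{Q2}) did not require $\tr h=0$. Its integrand differs from that of (\ref{sos}) by at most $C|\tr h|(|h|+|\eta|)$. By (\ref{skew}), the skew part of $\sigma$ is at most $C(|\Gamma|+|d\tr h|)$. Since $w\ge c\e^2$, we conclude that
$$\|h^*\|_0^2+\|\eta^*\|_0^2\lesssim\rho .$$
Now $(\Delta+Ric)X=b(k^*)-b(k)$, so $\|X\|_1\lesssim\rho^{1/2}$. Hence $k=k^*-\cL_Xg_\e$ satisfies $\|k\|_0\lesssim\rho^{1/2}$. The elliptic estimate $\|k\|_6\lesssim\|Lk\|_4+\|k\|_0$ then gives $1\lesssim\rho$. The negligible part of $\rho$ can be absorbed. Q.E.D.

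\medskip
Since $L$ has index zero, it is invertible, with $\|L^{-1}\|\lesssim1$. On a ball of fixed radius about $g_\e$ in $H^6$, the second derivative of $\cP:H^6\to H^4$ is $\lesssim1$. Moreover $\cP(g_\e)$ is negligible. By the contraction mapping principle, $\cP$ has a zero at negligible distance from $g_\e$. Its Ricci curvature is negative, so it is a stationary point, and by Theorem \ref{T1} it is $g_{sa}$.

The form $\theta_{sa}$ is then $C^0$-close to $s\,dz$, which has length $\sqrt2+o(1)$. So it has no zeros. Finally,
$$V(sa)=-\frac14\cE=\frac{\pi|\chi(F)|}{\e}+\frac{\e\,\ell(\psi)^2}{4}+O(\e^3),$$
which is the stated expansion. Q.E.D.

\section{The volume and the Thurston norm}

\subsection{Two convexity properties}

The function $V$ is real analytic by Lemma \ref{open}. Let $\Psi$ be the derivative of $(g_a,\theta_a)$ in a direction $\dot a\ne0$. It satisfies $\dot P=0$, $\dv\xi=0$ and $[\eta]=\dot a$. By (\ref{dV}) and (\ref{first}),
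\begin{equation}\label{hess}
dV=\tfrac12[\star\theta_a],\qquad \nabla^2V(\dot a,\dot a)=\frac12\int\ip{\xi,\eta}=\frac12Q(\Psi,\Psi).
\end{equation}
Since $\eta$ is not exact, $\Psi$ is not trivial. By Proposition \ref{pos} the Hessian of $V$ is positive definite. There is also a bound in the opposite direction.

\begin{lemma}\label{concave}
Let $f(s)=V(sa)$. Then $ff'/s$ is nonincreasing for $s>0$.
\end{lemma}

\pf We work at the stationary point in the class $sa$, and take $\dot a=[\theta]$. Let $\tilde\Psi$ be any variation with $\dot S=0$ and $[\tilde\eta]=[\theta]$. Then $Q(\Psi,\tilde\Psi-\Psi)=0$, because $\tilde\eta-\eta$ is exact. Applying Proposition \ref{pos} to $\tilde\Psi-\Psi$ gives
\begin{equation}\label{test}
2s^2f''=Q(\Psi,\Psi)\le Q(\tilde\Psi,\tilde\Psi).
\end{equation}

Start with $\Psi_0=(\theta\otimes\theta,\theta)$, for which $h=0$ and $\xi=\frac w2\theta$. By (\ref{curlm}), $\curl m=\frac12B\circ(\theta\times\cdot\,)$, and so $\tr(\sigma^2)=\frac14(p|B|^2-2|B\theta|^2)$. We have $B\theta=-\frac12dw$, and (\ref{boch}) gives $\int p|B|^2=\int(p^2w-\frac12|dw|^2)$. Thus by (\ref{sos}),
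$$Q(\Psi_0,\Psi_0)=\frac12\int pw-\frac14\int|dw|^2 .$$
By Lemma \ref{gauge}(b), $\Psi_0$ has $\dot S=\frac12\Delta w$, and $(2ug,0)$ has $\dot S=4(3-\Delta)u$. Solve $4(3-\Delta)u=-\frac12\Delta w$ and put $\tilde\Psi=\Psi_0+(2ug,0)$. Multiplying the equation by $u$ shows that $\|du\|_{L^2}\le\frac18\|dw\|_{L^2}$. By (\ref{Q}),
$$Q(\tilde\Psi,\tilde\Psi)=Q(\Psi_0,\Psi_0)+\frac14\int\ip{du,dw}\le\frac12\int pw .$$
Together with (\ref{test}), (\ref{fprime}) and the Cauchy--Schwarz inequality, this gives
$$s^2f''\le\frac14\int(2p-p^2)\le sf'-\frac{(sf')^2}{f},$$
which is equivalent to $(ff'/s)'\le0$. Q.E.D.

\subsection{Proof of Theorem \ref{T3}}

By (\ref{fprime}), the limit $V_\infty(a)=\lim_{s\to\infty}V(sa)/s$ exists and is finite. It is convex, hence continuous, and it is positively homogeneous. We claim that
\begin{equation}\label{Vinf}
V_\infty(a)=\frac{\pi}{\sqrt2}\|a\| .
\end{equation}
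For a primitive integral fibered class we have $\|a\|=|\chi(F)|$, and (\ref{Vinf}) follows from Theorem \ref{T4}. By homogeneity and continuity it holds on the closure of every fibered cone.

Let $a\neq0$ be any integral class. By Agol's theorems \cite{A1,A2}, there is a finite cover of $M$ on which the pull-back of $a$ lies in the closure of a fibered cone. Under a cover, $V$ is multiplied by the degree, by the uniqueness in Theorem \ref{T1}. The same is true of the Thurston norm, by Gabai \cite{Ga}. So (\ref{Vinf}) holds for integral classes, and hence for all classes.

Let $f(s)=V(sa)$ and $A=V_\infty(a)$. By convexity $f'$ increases to $A$, which gives the upper bound in (\ref{TN}). Also $ff'/s\to A^2$, so $ff'/s\ge A^2$ by Lemma \ref{concave}. Therefore
\begin{equation}\label{mono}
f(s)^2-A^2s^2\ \text{ is nondecreasing},
\end{equation}
which gives the lower bound.

Since the Hessian of $V$ is positive definite, $dV$ is a diffeomorphism onto an open set. Let $\Omega=\{c\in H^2(M,\R):c\le V_\infty\}$. By convexity $dV$ takes values in $\Omega$, hence in its interior. Conversely, if $c$ is interior to $\Omega$, then $V-c$ tends to $+\infty$ at infinity, and $dV=c$ at its minimum. The last assertion of the theorem now follows from (\ref{hess}) and (\ref{Vinf}). Q.E.D.

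\subsection{Proof of Corollary \ref{C1}}

The Thurston norm is linear on an open fibered cone. So the functions
$$a\mapsto2\sqrt2\,s\Big(V(sa)-\frac{\pi}{\sqrt2}s\|a\|\Big)$$
are convex there. By Theorem \ref{T4} they converge at rational points as $s\to\infty$. At $a/\|a\|$, with $a$ primitive integral, the limit is $|\chi(F)|\ell(\psi)^2$. Convex functions which converge on a dense subset of an open convex set converge locally uniformly to a convex function. This proves (a).

Comparing the values of (\ref{mono}) at $s=0$ and $s=\infty$, and using Theorem \ref{T4}, we get $V(0)^2\le\frac\pi2|\chi(F)|\ell(\psi)^2$. The Weil--Petersson norm is at most $\sqrt{2\pi|\chi(F)|}$ times the Teichm\"uller norm, so $\ell(\psi)\le\sqrt{2\pi|\chi(F)|}\log\lambda(\psi)$. This proves (b). Q.E.D.

\section*{Appendix}

The following lemma is due to Kojima \cite{Kj} and Sakai \cite{Sa} in constant curvature. We need it in variable curvature, where a proof by convexity is available.

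\begin{lemma}\label{drill}
Let $g$ be a negatively curved metric on a closed oriented hyperbolic three-manifold $M$. Let $\Lambda$ be a nonempty union of finitely many disjoint simple closed geodesics of $g$. Then $M\setminus\Lambda$ has a complete hyperbolic metric of finite volume.
\end{lemma}

\pf A sphere in $M\setminus\Lambda$ bounds a ball in $M$, and this ball cannot contain a closed geodesic. So $M\setminus\Lambda$ is irreducible. It is not Seifert fibered, since it has a hyperbolic Dehn filling. By Thurston's hyperbolization theorem \cite{T3}, it remains to show that every subgroup $H\cong\mathbb Z^2$ of $\pi_1(M\setminus\Lambda)$ is peripheral.

The image of $H$ in $\pi_1M$ lies in an infinite cyclic subgroup. The corresponding cover $\hat M$ of $M$ is an open solid torus with a geodesic core $c$. If $\hat\Lambda$ is the preimage of $\Lambda$, then $H\subset\pi_1(\hat M\setminus\hat\Lambda)$. The set $\hat\Lambda$ consists of a locally finite family of properly embedded geodesic lines, and possibly $c$.

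The distance $r$ to $c$ is proper and has no critical points off $c$. It is strictly convex along each line, so it has a single minimum there. Hence $\hat M\setminus\hat\Lambda$ is obtained from $\{r\le\delta\}\setminus\hat\Lambda$, for small $\delta$, by attaching one-handles.

If $c\not\subset\hat\Lambda$, the initial piece is a solid torus with finitely many diameters removed, and its fundamental group is free. If $c\subset\hat\Lambda$, its fundamental group is the peripheral group of $c$. So $\pi_1(\hat M\setminus\hat\Lambda)$ is either free, or the free product of a free group and that peripheral group. By the Kurosh subgroup theorem, $H$ is peripheral. Q.E.D.

\end{document}
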